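\documentclass[11pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\PV}{\operatorname{PV}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\J}{\mathcal J}
\newcommand{\bK}{\mathbf K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\,\mathrm d}

\title[Cylindrical tangent cones for the fractional perimeter]{Uniqueness of cylindrical tangent cones for the fractional perimeter}
\author{Claude}
\date{Autonomous unpublished manuscript}

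\begin{document}
\begin{abstract}
Suppose that a minimizer of the fractional $s$-perimeter in $\R^{8+k}$ has the cylinder over the Simons cone as a tangent cone, at a point or at infinity. We prove that this tangent cone is unique and is approached at a power rate, for every $s\in(0,1)$ and every $k$. The nearby points of the same density lie on a $k$-dimensional $C^{1,\alpha}$ manifold. For the classical perimeter the same cylinder is not integrable, and the known rates are logarithmic. The result follows from a criterion for cylinders over general cones with an isolated singularity. Its proof combines a Liouville theorem for minimizers, which prevents concentration along the singular axis, with a positivity property of the fractional kernel, which forces the indicial roots to be real.
\end{abstract}
\maketitle

\noindent\textbf{Mathematics Subject Classification (2020).} 49Q05, 53A10, 35R11.

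\noindent\textbf{Keywords.} Fractional perimeter, tangent cones, Simons cone, Jacobi fields.

\section{Introduction}

Fix $0<s<1$. The fractional perimeter of Caffarelli, Roquejoffre and Savin \cite{CRS} assigns to a set $E\subset\R^N$ and a bounded open set $\Omega$ the quantity
\[
P_s(E;\Omega)=\frac12\iint_{\R^{2N}\setminus(\Omega^c)^2}
\frac{|\chi_E(X)-\chi_E(Y)|}{|X-Y|^{N+s}}\dd X\dd Y.
\]
We call $E$ a minimizer in $\Omega$ if it minimizes $P_s(\cdot\,;\Omega)$ among sets which agree with it outside $\Omega$. It is an entire minimizer if this holds in every ball. At smooth boundary points a minimizer has zero fractional mean curvature,
\begin{equation}\label{eq:curvature}
H_E(X)=\PV\int_{\R^N}\frac{\sigma_E(Y)}{|X-Y|^{N+s}}\dd Y=0,
\qquad \sigma_E=\chi_{E^c}-\chi_E .
\end{equation}

At any $Z\in\partial E\cap\Omega$, the monotonicity formula of \cite{CRS} defines a density $\Theta_E(Z)$. It also shows that the subsequential $L^1_{\rm loc}$ limits of $(E-Z)/\rho$ as $\rho\to0$ are minimizing cones, the tangent cones at $Z$. Tangent cones at infinity of an entire minimizer are obtained by letting $\rho\to\infty$. The monotonicity formula does not decide whether the limit depends on the subsequence. This is the uniqueness problem for tangent cones.

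Singular minimizing cones were found only recently. The Simons cone
\begin{equation}\label{eq:simons}
K_S=\{(u,v)\in\R^4\times\R^4:|u|<|v|\}
\end{equation}
was shown to be a minimizer by Novaga and Paolini \cite{NP} for $s$ near one, and by del Pino and Wei \cite{DW2} for every $s$. Palatucci \cite{Pal} found an example in $\R^7$ for small $s$. For the stability of Lawson cones see \cite{DDPW,GQWZ}. In higher dimensions the basic singularity models are therefore the cylinders $K_S\times\R^k$. They also occur at infinity: the entire fractional minimal graphs of \cite{DW2} blow down to $K_S\times\R$. We have not found in the literature a result which decides uniqueness at a given point where one of these cylinders appears. The purpose of this paper is to prove such a result.

Two features of the problem stand in the way. The link of a cylinder is singular, so a nearby minimizer need not be a graph over it near the axis $\{0\}\times\R^k$. A linearization might then miss the part of the minimizer which is farthest from the cylinder. Moreover, the linearized equation is nonlocal and does not reduce to ordinary differential equations in the radius. Its indicial roots are the singular points of an operator-valued holomorphic function, and nonreal roots would produce solutions which oscillate through all scales.

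Our main theorem is as follows. We write $X=(x,y)$ with $y\in\R^k$.

\begin{theorem}\label{thm:main}
Let $0<s<1$, $k\ge0$ and $\bK=K_S\times\R^k$. There is $\alpha\in(0,1)$, independent of $k$, with the following properties.
\begin{enumerate}
\item[(i)] Let $E$ be a minimizer in a neighborhood of the origin, and let $\bK$ be a tangent cone of $E$ at $0$. Then $\bK$ is the only tangent cone at $0$, and for all small $\rho$,
\begin{equation}\label{eq:rate}
\dist(X,\partial\bK)\le C\rho^{1+\alpha}\qquad\hbox{for a.e. }X\in(E\triangle\bK)\cap B_\rho .
\end{equation}
The singular points of $\partial E$ near the origin satisfy $|x|\le C|X|^{1+\alpha}$.
\item[(ii)] In the same situation there is $\delta>0$ such that
\[
S=\{Z\in\partial E\cap B_\delta:\Theta_E(Z)\ge\Theta_{\bK}(0)\}
\]
is contained in a $k$-dimensional $C^{1,\alpha}$ submanifold. At each point of $S$ the tangent cone is unique and is congruent to $\bK$.
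\item[(iii)] Let $E$ be an entire minimizer, and let $\bK$ be a tangent cone of $E$ at infinity. Then it is the only one, and \eqref{eq:rate} holds for all large $\rho$ with $\rho^{1-\alpha}$ in place of $\rho^{1+\alpha}$.
\end{enumerate}
The constants $C$ and $\delta$ may depend on $E$.
\end{theorem}

No symmetry of $E$ is assumed, and nothing is assumed about its singular set.

Theorem~\ref{thm:main} is a case of a general criterion. Let $K\subset\R^n$, $n\ge3$, be an open minimizing cone, not a half-space, such that $\Sigma=\partial K\setminus\{0\}$ is smooth. Let $\nu$ be its outward normal and $\Gamma=\Sigma\cap S^{n-1}$ its link. The Jacobi operator of D\'avila, del Pino and Wei \cite{DDPW} is
\begin{equation}\label{eq:jacobi}
\J_\Sigma v(x)=\PV\int_\Sigma\frac{v(x')-v(x)\,\nu(x)\cdot\nu(x')}{|x-x'|^{n+s}}\dd S_{x'} .
\end{equation}
We assume that the following three conditions hold for some noninteger $\beta\in(0,n-1)$.
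\begin{enumerate}
\item[(H1)] There is a positive $\varphi\in C^\infty(\Gamma)$ such that $\psi=|x|^{-\beta}\varphi(x/|x|)$ satisfies $\J_\Sigma\psi<0$.
\item[(H2)] There is $\Phi\in C^\infty(\R^n\setminus\{0\})$, homogeneous of degree $1+\beta_0$ with $0<\beta_0<\beta$, such that $K=\{\Phi<0\}$ and $tH_{\{\Phi<t\}}\ge0$ on $\{\Phi=t\}$ for every $t\ne0$.
\item[(H3)] Let $v\in C^\infty(\Sigma)$ solve $\J_\Sigma v=0$ and be homogeneous of integer degree $\ell\in(-\beta,1]$. If $\ell<0$, then $v=0$. If $\ell=0$, then $v=a\cdot\nu$ for some $a\in\R^n$. If $\ell=1$, then $v=Ax\cdot\nu$ for some skew-symmetric matrix $A$.
\end{enumerate}
The first two conditions are forms of strict stability and strict minimality. The third is a nonresonance condition. All three concern the cross-section only.

\begin{theorem}\label{thm:general}
If $K$ satisfies {\rm(H1)--(H3)}, then the conclusions of Theorem~\ref{thm:main} hold for $\bK=K\times\R^k$ and every $k\ge0$.
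\end{theorem}

We do not treat cones which violate these conditions. For singular points of density less than $\Theta_{\bK}(0)$, we obtain only the confinement stated in (i).

\subsection{Relation with the classical problem}

For area-minimizing hypersurfaces, tangent cones with an isolated singularity are unique by the work of Allard and Almgren \cite{AA} and Simon \cite{S83}. Simon \cite{S93,S94} then treated cylinders under conditions on their Jacobi fields. Theorem~\ref{thm:general} is a fractional counterpart of his results.

The cylinder over $K_S$ does not satisfy Simon's conditions. At $s=1$ the function $|x|^{-2}$ is a Jacobi field on the Simons cone. It gives rise to a Jacobi field of degree one on the cylinder, with leading term $y^3|x|^{-2}$, which is not integrable. Sz\'ekelyhidi \cite{Sz} proved uniqueness for $k=1$ by developing a substitute for the \L ojasiewicz inequality. See \cite{FTW} for the other minimizing quadratic cone in $\R^8$, and \cite{U1,U2} for general $k$. For $s<1$, the corresponding radial exponent lies strictly between one and two \cite[Section 4]{DW2}, so this resonance disappears. We show that no other angular mode is resonant, for any $s$.

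In \cite{Sz}, concentration at the axis is excluded by barriers made of Hardt--Simon leaves \cite{HS} whose scale varies with $y$. Here we use a second blow-up at the axis instead, so that only barriers independent of $y$ are needed. A weighted rigidity assumption of a similar kind appears in the work of Fang and Han \cite{FH} on mean curvature flow. The choice of an extremal scale to control the tails of a blow-up sequence is familiar from nonlocal regularity theory; see Serra \cite{Se}. Logarithmic coordinates and a Mellin contour shift were used in \cite[Section 2]{DW1} for radial functions on the Simons cone, with $s$ near one. Lemma~\ref{lem:poles} makes this method available for general cones and all $s$.

\subsection{Outline of the proof}

We measure the distance from $E$ to $\bK$ at unit scale by the supremum of $|x|^\beta\dist(X,\partial\bK)$ over $(E\triangle\bK)\cap B_1$. Minimizing over rotations and rescaling gives an excess $e(E,\rho)$. The main step is to show that a small positive excess cannot satisfy
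\begin{equation}\label{eq:twosided}
e(E,\rho)\le2e(E,1)\max\{\rho,\rho^{-1}\}^\kappa\qquad\hbox{for all }\rho>0,
\end{equation}
where $\kappa>0$ is small. If it did, the normalized heights would converge to a Jacobi field of degree almost one at zero and at infinity. Such a field is generated by a rotation. Since the excess cannot concentrate at the axis, this rotation would lower it, a contradiction. The decay of the excess follows by applying this fact at a suitable scale.

\subsection{Organization of the paper}

Section~\ref{sec:linear} derives the linearized equation. Sections~\ref{sec:cone} and~\ref{sec:cylinder} classify Jacobi fields on the cone and on the cylinder; the hypotheses for the Simons cone are verified in Subsection~\ref{sec:simons}. Section~\ref{sec:axis} excludes concentration at the axis. The theorems are proved in Section~\ref{sec:decay}.

\subsection{Notation and standard facts}

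Except in Subsection~\ref{sec:simons}, $K$ satisfies (H1)--(H3). We put $N=n+k$, $M=\Sigma\times\R^k$, $L=\{0\}\times\R^k$, and
\[
r=|x|,\qquad d(X)=\dist(X,\partial\bK)\le r,\qquad
W(X)=r^{-\beta}(1+|X|)^p,\qquad p=1+\beta+\frac s2 .
\]
The operator $\J_M$ is given by \eqref{eq:jacobi} with $M$ and $N$ in place of $\Sigma$ and $n$. On functions independent of $y$ it is a positive multiple of $\J_\Sigma$, by integration in $y$. Likewise $H_{F\times\R^k}$ is a positive multiple of $H_F$. A \emph{Jacobi field} on $M$ is a smooth solution of $\J_Mv=0$ with $|v|\le CW$. Jacobi fields on $\Sigma$ are the case $k=0$. Inclusions of sets are understood up to null sets, and $\partial E$ is the measure-theoretic boundary.

We use the following properties of minimizers.
\begin{enumerate}
\item[(P1)] A sequence of minimizers $E_j$ in balls $B_{R_j}$, $R_j\to\infty$, has a subsequence converging in $L^1_{\rm loc}$ to an entire minimizer $E$. The boundaries converge locally in the Hausdorff distance. On each compact set, $E_j\triangle E$ eventually lies in any given neighborhood of $\partial E$ \cite[Sections 3 and 4]{CRS}.
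\item[(P2)] If a minimizer has an exterior tangent ball at $X\in\partial E$, then $H_E(X)\le0$ \cite[Theorem 5.1]{CRS}.
\item[(P3)] There is $\eta_0>0$ such that the following holds. If $E$ is a minimizer in $B_1$ and $\{X_N<-\eta_0\}\subset E\subset\{X_N<\eta_0\}$ in $B_1$, then $\partial E\cap B_{1/2}$ is a graph with universal bounds on all derivatives \cite[Theorem 6.1]{CRS}, \cite{BFV}.
\item[(P4)] For $Z\in\partial E$ there is a scale invariant nondecreasing function $\Theta_E(Z,\rho)$ of $\rho$, with limit $\Theta_E(Z)$ as $\rho\to0$. For an entire minimizer it is constant exactly when $E$ is a cone with vertex $Z$. For fixed $\rho$ it is continuous under the convergence in (P1) \cite[Section 8 and Proposition 9.1]{CRS}.
\end{enumerate}

We also use interior estimates for operators
\begin{equation}\label{eq:chartoperator}
\mathcal Aw(z)=\PV\int_U\frac{w(z)-w(z')}{|z-z'|^{N+s}}\,a(z,z')\dd z'+c(z)w(z)
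\end{equation}
on a ball $U\subset\R^{N-1}$. Here $c$ is smooth, $a$ is symmetric and bounded below by a positive constant, and $a(z,z+\varrho\vartheta)$ is smooth in $(z,\varrho,\vartheta)$, $|\vartheta|=1$, up to $\varrho=0$. In the interior $\mathcal A$ is an elliptic pseudodifferential operator of order $1+s$. For $U''\Subset U'\Subset U$ and every $m$,
\begin{equation}\label{eq:schauder}
\|w\|_{C^m(U'')}\le C\big(\|w\|_{L^\infty(U)}+\|\mathcal Aw\|_{C^m(U')}\big),
\end{equation}
with a uniform constant if the coefficients have uniform smooth bounds. See \cite{BFV,Fall} for the Schauder theory of such kernels.

\section{The linearized equation}\label{sec:linear}

The part of $\Sigma$ in $\{\varrho<r<2\varrho\}$ has area $C\varrho^{n-1}$, and the set $\{d\le t\}$ has volume at most $Ct\varrho^{n-1}$ in this annulus. Since $\beta<n-1$, summation over dyadic $\varrho$ gives
\begin{equation}\label{eq:tails}
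\frac1\eps\big|\{d\le\eps W,\ r\le\delta R\}\cap B_R\big|
+\int_{M\cap B_R\cap\{r\le\delta R\}}W\dd S
\le C\delta^{n-1-\beta}R^{N+s/2}
\end{equation}
for $\eps>0$, $0<\delta\le1$ and $R\ge1$. The kernel decays like $R^{-N-s}$. Hence these bounds are summable against it, both at the axis and at infinity.

In a graph chart of $M$, the equation $\J_Mv=0$ takes the form $\mathcal Av=f$, where $f$ is the integral over the rest of $M$. By \eqref{eq:schauder} and \eqref{eq:tails}, Jacobi fields with $|v|\le W$ are bounded in $C^\infty_{\rm loc}(M)$. By dominated convergence, their limits are Jacobi fields. For $X_0=(x_0,y_0)$ and $r_0=|x_0|$ we have $W(r_0x,y_0+r_0y)\le W(X_0)W(X)$. Rescaling therefore gives
\begin{equation}\label{eq:derivatives}
|\nabla^mv|\le C_mr^{-m}W .
\end{equation}

\begin{lemma}\label{lem:linearization}
Let $E_j$ be minimizers in $B_{R_j}$, $R_j\to\infty$. Suppose that
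\begin{equation}\label{eq:band}
E_j\triangle\bK\subset\{d\le\Lambda\eps_jW\},\qquad 0<\eps_j\to0,
\end{equation}
with a fixed $\Lambda$. Then, on each compact subset of $\{r>0\}$ and for large $j$, the boundary $\partial E_j$ is the normal graph of a function $h_j$ over $M$. Along a subsequence, $h_j/\eps_j$ converges in $C^\infty_{\rm loc}(M)$ to a Jacobi field $v$ with $|v|\le\Lambda W$.
\end{lemma}

\begin{proof}
Fix a point of $M$. By (P3), there is a small coordinate cylinder $\Omega=U\times(-\varrho,\varrho)$ about it in which $\bK$ and $E_j$ are the subgraphs of functions $g$ and $g_j$, with $|g|,|g_j|<\varrho/2$. The $g_j$ are bounded in every $C^m$, and $w_j=g_j-g$ satisfies $|w_j|\le C\eps_j$. In particular $g_j\to g$ smoothly.

Put $F(t)=\int_0^t(1+\tau^2)^{-(N+s)/2}\dd\tau$. Integration in the last variable gives, at $X=(z,g_j(z))$,
\[
H_{E_j}(X)=2\,\PV\int_UF\Big(\frac{g_j(z)-g_j(z')}{|z-z'|}\Big)\frac{\dd z'}{|z-z'|^{N-1+s}}+\Psi_{E_j}(X),
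\]
where
\[
\Psi_E(X)=\int_{\R^N\setminus\Omega}\frac{\sigma_E(Y)-\chi_{U\times\R}(Y)\sgn Y_N}{|X-Y|^{N+s}}\dd Y .
\]
Subtract the same formula for $\bK$ at $(z,g(z))$. Both curvatures vanish, so
\begin{equation}\label{eq:difference}
\mathcal A_jw_j(z)=\int_{\R^N\setminus\Omega}\frac{\sigma_{\bK}(Y)-\sigma_{E_j}(Y)}{|(z,g_j(z))-Y|^{N+s}}\dd Y .
\end{equation}
Here $\mathcal A_j$ has the form \eqref{eq:chartoperator}. Its coefficient $a_j$ is the mean of $2F'$ between the two difference quotients, and $c_j$ is the mean of $\partial_N\Psi_{\bK}$ between the two graphs. These coefficients have uniform smooth bounds and converge as $j\to\infty$. By \eqref{eq:tails}, the right side of \eqref{eq:difference} is $O(\eps_j)$ in $C^m(U')$ for every $m$. Thus \eqref{eq:schauder} bounds $w_j/\eps_j$ in $C^m(U'')$. A covering and a diagonal argument give the limit $v$.

The measures $\eps_j^{-1}(\sigma_{\bK}-\sigma_{E_j})\dd Y$ converge to $2v\dd S$ locally in $\{r>0\}$. By \eqref{eq:tails}, the regions $\{r<\delta\}$ and $\{|Y|>1/\delta\}$ contribute to \eqref{eq:difference} at most $\eps_j$ times a quantity which tends to zero with $\delta$. We may therefore divide \eqref{eq:difference} by $\eps_j$ and pass to the limit. The result says that the first variation of the curvature in the direction $v\nu$ vanishes. For compactly supported $v$ this first variation is $-2\J_Mv$, by \cite[Proposition B.1]{DDPW}; tangential motion of the evaluation point has no effect because $H_{\bK}=0$. For the part of $v$ supported away from the evaluation point, the same formula is immediate. Hence $\J_Mv=0$.
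\end{proof}

The proof uses only that $\beta\in(0,n-1)$. If $\xi$ is a Killing field of $\R^N$, the sets $\exp(\eps_j\xi)\bK$ satisfy \eqref{eq:band}, because $W\ge1+|X|$. Thus $\xi\cdot\nu$ is a Jacobi field.

\section{Jacobi fields on the cone}\label{sec:cone}

\subsection{The indicial operator}

Set
\[
b=\frac{n-2-s}2,\qquad q=\frac{n+s}2,\qquad
G(\tau,\theta,\theta')=(2\cosh\tau-2\theta\cdot\theta')^{-q},
\]
and let $\cG_\tau$ be the operator on $L^2(\Gamma)$ with kernel $G(\tau,\cdot,\cdot)$. It is compact for $\tau\ne0$. Since $\dim\Gamma=n-2$,
\begin{equation}\label{eq:Gbounds}
\|\cG_\tau\|\le C|\tau|^{-2-s}\quad(|\tau|\le1),\qquad
\|\cG_\tau\|\le Ce^{-q|\tau|}\quad(|\tau|\ge1).
\end{equation}
Write $x=e^t\theta$, $x'=e^{t+\tau}\theta'$ and $v=r^{-b}u(t,\theta)$. Then $|x-x'|^2=rr'(2\cosh\tau-2\theta\cdot\theta')$, and \eqref{eq:jacobi} becomes
\begin{equation}\label{eq:logoperator}
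r^{b+1+s}\J_\Sigma v=\cL u(t):=T_0u(t)+\frac12\int_\R\cG_\tau\big[u(t+\tau)+u(t-\tau)-2u(t)\big]\dd\tau .
\end{equation}
Here
\[
T_0f(\theta)=\PV\int_\Gamma\int_\R\big[f(\theta')-f(\theta)\cosh(b\tau)\,\nu(\theta)\cdot\nu(\theta')\big]G\dd\tau\dd\theta' .
\]
Changing the truncation in the principal value has no effect, since the numerator is an odd linear term plus a term of second order.

The operator $T_0$ is the sum of a difference operator with the positive symmetric kernel $\int G\dd\tau$ and a bounded potential. For $|\Re\zeta|<q$ we have $\cL(e^{\zeta t}f)=e^{\zeta t}T(\zeta)f$, where
\begin{equation}\label{eq:indicial}
T(\zeta)=T_0+B(\zeta),\qquad B(\zeta)=\int_\R(\cosh\zeta\tau-1)\,\cG_\tau\dd\tau .
\end{equation}
By \eqref{eq:Gbounds}, $B$ is a holomorphic family of compact operators. A function of degree $\ell$ corresponds to $\zeta=b+\ell$.

For real $\zeta$ the kernel of $B(\zeta)$ is nonnegative. Hence (H1) gives $T_0\varphi\le T(b-\beta)\varphi\le-c_0\varphi$ for some $c_0>0$. The ground state substitution $f=\varphi\tilde f$ then yields
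\begin{equation}\label{eq:coercive}
-\langle T_0f,f\rangle\ge\int_\Gamma\frac{-T_0\varphi}{\varphi}|f|^2\ge c_0\|f\|^2 .
\end{equation}
From now on $T_0$ denotes the self-adjoint Friedrichs extension from $C^\infty(\Gamma)$. It is invertible. By the analytic Fredholm theorem, $T(\zeta)^{-1}=(I+T_0^{-1}B(\zeta))^{-1}T_0^{-1}$ is meromorphic in $|\Re\zeta|<q$, and its poles are the points where $T(\zeta)$ has a kernel.

\begin{lemma}\label{lem:poles}
The poles of $T(\zeta)^{-1}$ are real, and $\|T(\zeta)^{-1}\|\le1/c_0$ when $|\Im\zeta|\ge|\Re\zeta|$. If $T(\zeta)f=0$ and $f\ne0$, then $\langle B'(\zeta)f,f\rangle\ne0$.
\end{lemma}

\begin{proof}
The generating function of the Gegenbauer polynomials gives, for $\tau\ne0$,
\[
G(\tau,\theta,\theta')=\sum_{j\ge0}e^{-\mu_j|\tau|}C_j^{(q)}(\theta\cdot\theta'),\qquad\mu_j=q+j .
\]
Since $q>(n-2)/2$, each $C_j^{(q)}$ is a combination with nonnegative coefficients of the zonal harmonics $C_i^{((n-2)/2)}$ of $S^{n-1}$ \cite[(18.18.16)]{DLMF}. It is therefore a positive semidefinite kernel on $S^{n-1}$, and hence on $\Gamma$. Thus
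\[
\langle\cG_\tau f,f\rangle=\sum_je^{-\mu_j|\tau|}P_j(f),\qquad P_j(f)\ge0 .
\]
Positivity and \eqref{eq:Gbounds} allow termwise integration in \eqref{eq:indicial}. We obtain
\begin{equation}\label{eq:pick}
\langle B(\zeta)f,f\rangle=\sum_j\Big(\frac{2\mu_j}{\mu_j^2-\zeta^2}-\frac2{\mu_j}\Big)P_j(f).
\end{equation}

If $\Re\zeta^2\le0$, then $|\mu_j^2-\zeta^2|\ge\mu_j^2$, and each term has nonpositive real part. With \eqref{eq:coercive} this gives the bound on $T(\zeta)^{-1}$. In particular $\Re\zeta\ne0$ at a pole.

Now let $T(\zeta)f=0$ with $f\ne0$. Some $P_j(f)$ is positive, since otherwise $\langle T_0f,f\rangle=0$. The imaginary part of $\langle T(\zeta)f,f\rangle=0$ reads
\[
\Im(\zeta^2)\sum_j\frac{2\mu_jP_j(f)}{|\mu_j^2-\zeta^2|^2}=0 .
\]
Hence $\zeta$ is real. Differentiating \eqref{eq:pick} gives $\langle B'(\zeta)f,f\rangle=4\zeta\sum_j\mu_j(\mu_j^2-\zeta^2)^{-2}P_j(f)\ne0$.
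\end{proof}

\subsection{Almost homogeneous solutions}

The poles are discrete. We can thus fix $\kappa>0$, depending only on $K$, $s$ and $\beta$, such that
\begin{equation}\label{eq:kappa}
\kappa<s/4,\qquad 2\kappa<\dist(\beta,\mathbb Z),
\end{equation}
and such that there is no pole with $0<|\zeta-b-\ell|\le2\kappa$ for any integer $\ell\in(-\beta,1]$. Write
\[
\mathfrak m(\rho)=\max\{\rho,\rho^{-1}\}^\kappa .
\]

\begin{proposition}\label{prop:homogeneous}
Let $\ell\in(-\beta,1]$ be an integer. A Jacobi field on $\Sigma$ with $|v|\le Cr^\ell\mathfrak m(r)$ is homogeneous of degree $\ell$.
\end{proposition}

\begin{proof}
Put $\zeta_0=b+\ell$. By \eqref{eq:kappa}, $[\zeta_0-2\kappa,\zeta_0+2\kappa]\subset(-q,q)$. The functions $v(\rho\,\cdot)/(\rho^\ell\mathfrak m(\rho))$ are Jacobi fields bounded by $CW$, uniformly in $\rho$. Hence $u=r^bv$ and all its derivatives in $(t,\theta)$ are $O(e^{\zeta_0t+\kappa|t|})$.

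Let $\chi(t)$ be smooth, zero for $t\le0$ and one for $t\ge1$. Set $u_+=\chi u$, $u_-=u-u_+$ and
\[
f=\cL u_+=-\cL u_- .
\]
Use the first expression for $t\le-1$ and the second for $t\ge2$. By \eqref{eq:Gbounds}, $f$ and its $t$-derivatives are $O(e^{-q|t|})$ in $L^2(\Gamma)$. Thus $\widehat f(\zeta)=\int e^{-\zeta t}f(t)\dd t$ is holomorphic in $|\Re\zeta|<q$ and rapidly decreasing in closed substrips.

We have $T\widehat u_+=\widehat f$ on $\Re\zeta=\zeta_0+2\kappa$ and $T\widehat u_-=-\widehat f$ on $\Re\zeta=\zeta_0-2\kappa$. By Fourier inversion,
\[
u(t)=\frac1{2\pi i}\Big(\int_{\Re\zeta=\zeta_0+2\kappa}-\int_{\Re\zeta=\zeta_0-2\kappa}\Big)e^{\zeta t}T(\zeta)^{-1}\widehat f(\zeta)\dd\zeta .
\]
Lemma~\ref{lem:poles} allows us to close the contour, and the only possible pole inside is $\zeta_0$. So either $u=0$, or $u=e^{\zeta_0t}\sum_{i\le m}t^if_i$ with $f_m\ne0$. The $f_i$ are smooth, being linear combinations of values of $u$.

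If $m\ge1$, the two highest powers of $t$ in $\cL u=0$ give
\[
T(\zeta_0)f_m=0,\qquad T(\zeta_0)f_{m-1}+mB'(\zeta_0)f_m=0 .
\]
Since $T(\zeta_0)$ is self-adjoint, $\langle B'(\zeta_0)f_m,f_m\rangle=0$. This contradicts Lemma~\ref{lem:poles}. Hence $m=0$.
\end{proof}

\subsection{The Simons cone}\label{sec:simons}

We need two results of del Pino and Wei, both valid for all $0<s<1$. Let $K=K_S$.
\begin{enumerate}
\item[(a)] $K_S$ is a minimizer. For $\Phi=|u|^4-|v|^4$ and $t\ne0$, the curvature of $\{\Phi<t\}$ has the sign of $t$ at every boundary point \cite[Theorem 1.1 and Lemma 3.1]{DW2}.
\item[(b)] $\J_\Sigma(r^{-1})>0>\J_\Sigma(r^{-2})$ \cite[Section 4]{DW2}.
\end{enumerate}

\begin{proposition}\label{prop:simons}
For every $0<s<1$, the cone $K_S$ satisfies {\rm(H1)--(H3)} with $\beta=4-s$.
\end{proposition}

\begin{proof}
Condition (H2) is (a), with $\beta_0=3$. For the other two we use formula \eqref{eq:indicial}, which does not depend on the hypotheses. Here $b=3-s/2$, and $\Gamma$ is a product of two three-spheres. Two points of $\Gamma$ satisfy $\theta\cdot\theta'=\nu(\theta)\cdot\nu(\theta')=(a_1+a_2)/2$, where $a_1,a_2$ are the cosines of their angles in the two factors.

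For real $\zeta$, the operator $T(\zeta)$ is symmetric and commutes with $O(4)\times O(4)$. It therefore acts by a scalar $\lambda_{ij}(\zeta)$ on products of spherical harmonics of degrees $i$ and $j$. Let $p_i$ be the zonal polynomial of $S^3$ with $p_i(1)=1$, and let $\mathbb E$ denote the average over $\Gamma$. Evaluation on $p_i(a_1)p_j(a_2)$ gives
\[
\lambda_{ij}(\zeta)=|\Gamma|\int_\R\mathbb E\,
\frac{\cosh(\zeta\tau)p_i(a_1)p_j(a_2)-\cosh(b\tau)(a_1+a_2)/2}{(2\cosh\tau-a_1-a_2)^q}\dd\tau .
\]
The numerator vanishes to second order at the singularity, so the integral converges absolutely. Insert $z^{-q}=c_q\int_0^\infty\xi^{q-1}e^{-\xi z}\dd\xi$, and put
\[
k_\zeta(\xi)=\int_\R e^{-2\xi\cosh\tau}\cosh(\zeta\tau)\dd\tau,\qquad
g_i(\xi)=\mathbb E\big[p_i(a_1)e^{\xi a_1}\big]=\frac{2I_{i+1}(\xi)}\xi ,
\]
where $I_i$ is the modified Bessel function. Then
\begin{equation}\label{eq:modes}
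\lambda_{ij}(\zeta)=c_q|\Gamma|\int_0^\infty\xi^{q-1}\big[k_\zeta\,g_ig_j-k_b\,g_0g_1\big]\dd\xi .
\end{equation}

The functions $g_i$ are positive and strictly decreasing in $i$ \cite[Section 10.37]{DLMF}. They also satisfy the Tur\'an inequality $g_0g_2<g_1^2$. Indeed, by \cite[(10.31.3)]{DLMF}, the coefficients of $\xi^{2l+4}$ in $I_1I_3$ and in $I_2^2$ are positive and have ratio $(l+2)/(l+3)$. Finally, \eqref{eq:modes} shows that each $\lambda_{ij}$ is even and strictly increasing in $|\zeta|$.

\emph{The radial mode.} By (b), $\lambda_{00}(\zeta)<0$ for $|\zeta|\le b-2=1-s/2$, and $\lambda_{00}(\zeta)>0$ for $|\zeta|\ge b-1$. Since $|b-\beta|=1-s/2$, condition (H1) holds with $\varphi=1$. The degrees in (H3) are $\ell=-3,\dots,1$. We have $\lambda_{00}(b+\ell)<0$ for $\ell=-3,-2$, because $s/2<1-s/2$. We have $\lambda_{00}(b+\ell)>0$ for $\ell=-1,0,1$. So the radial mode never occurs.

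\emph{Nonradial modes with $\ell\le0$.} By \eqref{eq:modes}, $\lambda_{10}(b)=\lambda_{01}(b)=0$. If $-3\le\ell\le-1$, then $|b+\ell|<b$, and $\lambda_{ij}(b+\ell)\le\lambda_{10}(b+\ell)<0$. If $\ell=0$ and $i+j\ge2$, then $\lambda_{ij}(b)<0$. The remaining modes $(1,0)$ and $(0,1)$ of degree zero are the functions $a\cdot\nu$, since $\nu=(u,-v)/r$.

\emph{Nonradial modes with $\ell=1$.} We have $\lambda_{10}(b+1)=\lambda_{01}(b+1)>0$. The mode $(1,1)$ is spanned by the functions $u_iv_j/r$. These are the normal components of the rotations which mix the two factors, so $\lambda_{11}(b+1)=0$. For all other pairs with $i+j\ge2$ we have $g_ig_j<g_1^2$. This follows from monotonicity if $i,j\ge1$, and from monotonicity and the Tur\'an inequality if one index is zero. Hence $\lambda_{ij}(b+1)<0$ for these pairs. This proves (H3).
\end{proof}

\section{A Liouville theorem on the cylinder}\label{sec:cylinder}

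\begin{lemma}\label{lem:linearliouville}
A Jacobi field on $M$ with $|v|\le Cr^{-\beta}$ is zero.
\end{lemma}

\begin{proof}
Let $\psi$ be as in (H1), and suppose that $m=\sup|v|/\psi>0$. After a change of sign, there are points $(x_j,y_j)$ at which $v/\psi\to m$. With $r_j=|x_j|$, the Jacobi fields $r_j^\beta v(r_jx,y_j+r_jy)$ are bounded by $m\psi$ in absolute value. A subsequence converges to a Jacobi field $v_\infty\le m\psi$, with equality at some $X\in M$. At this point
\[
0\le\int_M\frac{(m\psi-v_\infty)(Y)}{|X-Y|^{N+s}}\dd S_Y=m\,\J_M\psi(X)<0,
\]
which is absurd.
\end{proof}

\begin{lemma}\label{lem:polynomial}
Every Jacobi field on $M$ is a polynomial in $y$, with coefficients depending on $x$.
\end{lemma}

\begin{proof}
Fix an integer $m>2p$, a multi-index $\gamma$ with $|\gamma|=m$, and $\eta\in C_c^\infty(\R^k)$. Let $u=\partial_y^\gamma(v*\eta)$, with convolution in $y$. This is a Jacobi field, and it suffices to show that it vanishes. Place the derivatives on $\eta$ when $r\le1$, and use \eqref{eq:derivatives} when $r\ge1$. This gives
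\begin{equation}\label{eq:mollified}
r^\beta|u|\le C(1+r)^{p-m}(1+|y|)^p .
\end{equation}

Suppose that $u\ne0$. For $R\ge1$ let
\[
S_R=\sup_M\frac{r^\beta|u|}{(R+|y|)^p}\ge cR^{-p},
\]
and choose $(x_R,y_R)$ where the quotient is at least $S_R/2$. By \eqref{eq:mollified}, $r_R=|x_R|\le CR^{p/(m-p)}=o(R)$. The Jacobi fields
\[
u_R(X)=\frac{r_R^\beta\,u(r_Rx,y_R+r_Ry)}{S_R(R+|y_R|)^p}
\]
satisfy $|u_R|\le r^{-\beta}(1+r_R|y|/R)^p$. Also $|u_R|\ge1/2$ at a point of $\Gamma\times\{0\}$. As $R\to\infty$, a subsequence converges to a nonzero Jacobi field bounded by $r^{-\beta}$. This contradicts Lemma~\ref{lem:linearliouville}.
\end{proof}

\begin{proposition}\label{prop:rotations}
Let $v$ be a Jacobi field on $M$ with
\begin{equation}\label{eq:degreeone}
|v|\le Cr^{-\beta}|X|^{1+\beta}\,\mathfrak m(|X|).
\end{equation}
Then $v=AX\cdot\nu$ for a skew-symmetric $N\times N$ matrix $A$.
\end{proposition}

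\begin{proof}
By Lemma~\ref{lem:polynomial}, $v=\sum_{|\gamma|\le m}y^\gamma v_\gamma(x)$. The coefficients of a polynomial are controlled by its values on a ball. Using the balls $|y|\le r$ and $|y|\le1$ in \eqref{eq:degreeone}, we find
\begin{equation}\label{eq:coefficients}
|v_\gamma|\le Cr^{1-|\gamma|}\mathfrak m(r)\quad(r>0),\qquad
|v_\gamma|\le Cr^{-\beta}\quad(r\le1).
\end{equation}
The top coefficients, with $|\gamma|=m$, are finite differences of $v$ in $y$. They are therefore Jacobi fields on $\Sigma$.

Put $\ell=1-m$. If $\ell<-\beta$, then $\ell+\kappa<-\beta$. In this case \eqref{eq:coefficients} gives $|v_\gamma|\le Cr^{-\beta}$ everywhere, and $v_\gamma=0$ by Lemma~\ref{lem:linearliouville}. If $\ell>-\beta$, Proposition~\ref{prop:homogeneous} shows that $v_\gamma$ is homogeneous of degree $\ell$, and (H3) applies. Descending in $m$, we conclude that
\[
v=v_0(x)+\sum_iy_i\,a_i\cdot\nu,\qquad a_i\in\R^n .
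\]
The sum is the normal component of the rotation field $(x,y)\mapsto(\sum_iy_ia_i,-a_1\cdot x,\dots,-a_k\cdot x)$. Hence $v_0$ is a Jacobi field too. By \eqref{eq:coefficients}, Proposition~\ref{prop:homogeneous} and (H3), it is generated by a rotation of $\R^n$.
\end{proof}

\section{The estimate near the axis}\label{sec:axis}

We first prove the nonlinear version of Lemma~\ref{lem:linearliouville}, by sliding the leaves of the foliation as in \cite{HS}. This is the only use of (H2).

\begin{lemma}\label{lem:rigidity}
If $E$ is an entire minimizer in $\R^N$ and $E\triangle\bK\subset\{d\le Cr^{-\beta}\}$, then $E=\bK$.
\end{lemma}

\begin{proof}
Regard $\Phi$ as a function on $\R^N$. Since $|\Phi|\le Cr^{\beta_0}d$ and $d\le r$,
\begin{equation}\label{eq:Phibound}
|\Phi|\le C\min\{r^{1+\beta_0},r^{\beta_0-\beta}\}\qquad\hbox{on }E\triangle\bK\hbox{ and on }\partial E .
\end{equation}
Thus $t=\operatorname{ess\,sup}_E\Phi$ is finite. Suppose that $t>0$. Where $\Phi$ is positive it increases under dilation of $x$, so there are $(x_j,y_j)\in\partial E$ with $\Phi(x_j)\to t$. By \eqref{eq:Phibound} the $x_j$ are bounded.

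By (P1), a subsequence of $E-(0,y_j)$ converges to an entire minimizer $E'\subset F=\{\Phi<t\}$, and $\partial E'$ meets the smooth hypersurface $\partial F$ at a point $X$. The bound \eqref{eq:Phibound} holds for $E'$ as well. Its right side tends to zero as $r\to\infty$, so $F\setminus E'$ has positive measure. By (H2),
\[
H_{E'}(X)=H_F(X)+2\int_{F\setminus E'}\frac{\dd Y}{|X-Y|^{N+s}}>0 .
\]
This contradicts (P2). Hence $E\subset\bK$. The same argument applied to $E^c$ and $-\Phi$ gives the opposite inclusion.
\end{proof}

For a measurable set $E$ define
\begin{equation}\label{eq:D}
\omega=r^\beta d,\qquad D(E)=\operatorname*{ess\,sup}_{(E\triangle\bK)\cap B_1}\omega\in[0,1].
\end{equation}

\begin{proposition}\label{prop:nonconcentration}
In the situation of Lemma~\ref{lem:linearization}, suppose that $h_j/\eps_j\to0$ locally on $M$. Then $D(E_j)/\eps_j\to0$.
\end{proposition}

\begin{proof}
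If not, along a subsequence there are density points $X_j=(x_j,y_j)\in B_1$ of $E_j\triangle\bK$ with $\omega(X_j)\ge c\eps_j$. Away from the axis, $E_j\triangle\bK$ is the region between $M$ and the graph of $h_j$. Therefore $r_j=|x_j|\to0$. Put
\[
\widetilde E_j=\frac{E_j-(0,y_j)}{r_j},\qquad
\widetilde X_j=\Big(\frac{x_j}{r_j},0\Big),\qquad
\tilde\eps_j=\frac{\eps_j}{r_j^{1+\beta}} .
\]
Then $c\tilde\eps_j\le d(\widetilde X_j)\le1$, and \eqref{eq:band} gives
\begin{equation}\label{eq:secondband}
\widetilde E_j\triangle\bK\subset\big\{d\le\Lambda\tilde\eps_j\,r^{-\beta}(2+r_j|X|)^p\big\}.
\end{equation}
We may assume that $\tilde\eps_j$ converges.

If the limit is zero, Lemma~\ref{lem:linearization} applies to $\widetilde E_j$. It produces a Jacobi field with $|v|\le2^p\Lambda r^{-\beta}$ and with $|v|\ge c$ at a point of $\Gamma\times\{0\}$. This contradicts Lemma~\ref{lem:linearliouville}.

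If the limit is positive, a subsequence of $\widetilde E_j$ converges to an entire minimizer. By \eqref{eq:secondband} and Lemma~\ref{lem:rigidity}, this minimizer is $\bK$. Then (P1) gives $d(\widetilde X_j)\to0$, contrary to $d(\widetilde X_j)\ge c\tilde\eps_j$.
\end{proof}

\section{The decay of the excess}\label{sec:decay}

\subsection{Rigid motions}

Define the excess by
\[
e(E,\rho)=\inf_{Q\in O(N)}D(QE/\rho)\le1 .
\]
By homogeneity, for $\rho'\le\rho$,
\begin{equation}\label{eq:scaling}
D(E/\rho')\le(\rho/\rho')^{1+\beta}D(E/\rho),\qquad
e(E,\rho')\le(\rho/\rho')^{1+\beta}e(E,\rho).
\end{equation}

The number $D(E)$ is the larger of the essential suprema of $r^\beta\dist(X,\bK)$ over $E\cap B_1$ and of $r^\beta\dist(X,\bK^c)$ over $B_1\setminus E$. If $|Q-I|=t$, then $Q$ changes $r$ and these two distances by at most $t$ in $B_1$. Considering the cases $r\ge t$ and $r<t$, we have $(r+t)^\beta(d+t)\le C(r^\beta d+t)$ whenever $0\le d\le r\le1$. Therefore
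\begin{equation}\label{eq:triangle}
D(QE)\le C\big(D(E)+|Q-I|\big).
\end{equation}
The same description and (P1) show that
\begin{equation}\label{eq:continuity}
e(E_j,1)\to e(F,1)\qquad\hbox{if minimizers $E_j$ converge, as in (P1), to a cone $F$.}
\end{equation}

Let $\mathsf G$ be the group of rigid motions which preserve $\bK$. They preserve the singular set $L$, and hence $\omega$. Their linear parts also belong to $\mathsf G$. We measure distances between rigid motions in $L^\infty(B_1)$.

\begin{lemma}\label{lem:motions}
Let $\mathsf T$ be a rigid motion with $|\mathsf T(0)|\le1$. Suppose that, for some set $E$, we have $\omega\le a$ almost everywhere on $(E\triangle\bK)\cap B_1$ and on $(\mathsf TE\triangle\bK)\cap\mathsf TB_1$. Then $\dist(\mathsf T,\mathsf G)\le Ca$.
\end{lemma}

\begin{proof}
Since $\bK\triangle\mathsf T^{-1}\bK\subset(E\triangle\bK)\cup\mathsf T^{-1}(\mathsf TE\triangle\bK)$, we have
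\begin{equation}\label{eq:between}
\min\{\omega(X),\omega(\mathsf TX)\}\le a\qquad\hbox{on }(\bK\triangle\mathsf T^{-1}\bK)\cap B_1 .
\end{equation}
Suppose that there are $\mathsf T_j$ and $a_j$ as in the statement with $a_j/\dist(\mathsf T_j,\mathsf G)\to0$. Then $a_j\to0$. A subsequential limit $\mathsf T$ satisfies $\mathsf T^{-1}\bK=\bK$ in $B_1$. So $\mathsf T(0)$ is a singular point of $\partial\bK$, the set $\mathsf T^{-1}\bK$ is a cone with vertex $0$, and $\mathsf T\in\mathsf G$.

We can thus write $\mathsf T_j=g_j\exp(t_j\xi_j)$, where $g_j\in\mathsf G$, $c\dist(\mathsf T_j,\mathsf G)\le t_j\to0$, and $\xi_j\to\xi$ are unit vectors in a fixed complement of the Lie algebra of $\mathsf G$. Condition \eqref{eq:between} does not depend on $g_j$, so we take $g_j=I$.

The function $\xi\cdot\nu$ does not vanish identically on $M\cap B_1$. Otherwise it would vanish on $M$, being affine along rays. Then $\xi\cdot\nabla\chi_{\bK}=0$, and the flow of $\xi$ would preserve $\bK$. Choose $X_0\in M\cap B_1$ with $\xi\cdot\nu(X_0)=2c_1\ne0$, and let $X_j=X_0-c_1t_j\nu(X_0)$. The signed distances of $X_j$ and $\mathsf T_jX_j$ from $M$ are $-c_1t_j$ and $c_1t_j+o(t_j)$. By \eqref{eq:between}, $a_j\ge ct_j$, a contradiction.
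\end{proof}

\begin{lemma}\label{lem:chain}
Suppose that $e(E,2^i)\le a_i$, with $a_i>0$, for $i$ in an interval of integers. Then there are $Q_i\in O(N)$ with
\[
D(2^{-i}Q_iE)\le2a_i,\qquad|Q_{i+1}-Q_i|\le C(a_i+a_{i+1}).
\]
\end{lemma}

\begin{proof}
Choose $Q_i$ satisfying the first inequality. By \eqref{eq:scaling} and Lemma~\ref{lem:motions}, applied to $2^{-i}Q_iE$, the matrix $Q_{i+1}Q_i^{-1}$ is within $C(a_i+a_{i+1})$ of $\mathsf G\cap O(N)$. Multiplying $Q_i$ on the left by an element of this group preserves the first inequality. Doing so successively, starting from one index, gives the second.
\end{proof}

\subsection{The main estimate}

\begin{proposition}\label{prop:key}
There is $\eps_0>0$ such that no minimizer $E$ in $B_{1/\eps_0}$ satisfies both $0<e(E,1)\le\eps_0$ and \eqref{eq:twosided}.
\end{proposition}

\begin{proof}
Otherwise there are minimizers $E_j$ in $B_j$ which satisfy \eqref{eq:twosided}, with $0<\eps_j=e(E_j,1)\to0$. Apply Lemma~\ref{lem:chain} with $a_i=2\eps_j2^{\kappa|i|}$, $i\in\mathbb Z$. After rotating $E_j$ we may assume that $Q_0=I$. Summation gives $|Q_i-I|\le C\eps_j2^{\kappa|i|}$. By \eqref{eq:triangle} and \eqref{eq:scaling},
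\begin{equation}\label{eq:allscales}
D(E_j/\rho)\le C\eps_j\,\mathfrak m(\rho)\qquad\hbox{for all }\rho>0 .
\end{equation}
It follows that
\[
d(X)\le C\eps_jr^{-\beta}|X|^{1+\beta}\mathfrak m(|X|)\le C\eps_jW(X)\qquad\hbox{a.e. on }E_j\triangle\bK .
\]
By Lemma~\ref{lem:linearization}, a subsequence of $h_j/\eps_j$ converges to a Jacobi field satisfying \eqref{eq:degreeone}. By Proposition~\ref{prop:rotations}, this field is $AX\cdot\nu$ with $A$ skew-symmetric.

Let $E_j'=\exp(-\eps_jA)E_j$. By \eqref{eq:triangle}, these sets also satisfy \eqref{eq:allscales}. Their heights divided by $\eps_j$ converge locally to zero. Proposition~\ref{prop:nonconcentration} gives $D(E_j')=o(\eps_j)$. But $D(E_j')\ge e(E_j,1)=\eps_j$.
\end{proof}

The excess of a cone does not depend on $\rho$. Hence no minimizing cone has excess in $(0,\eps_0]$, and $\bK$ is isolated among minimizing cones, up to rotations. This keeps the excess small at all scales where a minimizer is nearly conical.

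\begin{lemma}\label{lem:persistence}
Let minimizers $E_j$ converge to $\bK$ as in {\rm(P1)}, and let $0\le\tau_j<1$. Suppose that every subsequential limit of $E_j/\rho_j$ is a cone whenever $\rho_j\in(\tau_j,1]$. Then $\sup_{\tau_j<\rho\le1}e(E_j,\rho)\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:scaling} it suffices to consider dyadic radii. Fix $0<\eta\le2^{-1-\beta}\eps_0$. Suppose that, for infinitely many $j$, the excess is larger than $\eta$ at some dyadic radius in $(\tau_j,1]$. Let $\rho_j$ be the largest such radius. By \eqref{eq:continuity}, $\rho_j<1$ for large $j$. Then \eqref{eq:scaling} gives $\eta<e(E_j,\rho_j)\le\eps_0$. A subsequence of $E_j/\rho_j$ converges to a minimizing cone with excess in $[\eta,\eps_0]$, which is impossible.
\end{proof}

\begin{proposition}\label{prop:decay}
Let $E$ be a minimizer in $B_{1/\eps_0}$ with $e(E,\rho)\le\eps_0$ for all $\rho\le1$. Then there is $Q\in O(N)$ such that
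\begin{equation}\label{eq:decay}
D(QE/\rho)\le C\rho^\kappa\qquad(0<\rho\le1).
\end{equation}
If instead $E$ is an entire minimizer with $e(E,\rho)\le\eps_0$ for all $\rho\ge1$, then $D(QE/\rho)\le C\rho^{-\kappa}$ for $\rho\ge1$ and some $Q\in O(N)$. The constant does not depend on $E$.
\end{proposition}

\begin{proof}
Fix $\tau\in(0,1]$ and let
\[
m=\sup_{\rho>0}\frac{e(E,\rho)}{\max\{\rho,\tau\}^\kappa}<\infty .
\]
Suppose that $m>0$, and choose $\rho_*$ at which the quotient is at least $m/2$. For every $\rho>0$,
\[
e(E,\rho\rho_*)\le m\max\{\rho\rho_*,\tau\}^\kappa\le2e(E,\rho_*)\max\{\rho,1\}^\kappa .
\]
If $\rho_*\le1$, the set $E/\rho_*$ contradicts Proposition~\ref{prop:key}. Hence $\rho_*>1$ and $m\le2$. In all cases $e(E,\tau)\le2\tau^\kappa$.

Now apply Lemma~\ref{lem:chain} with $a_i=2^{1+\kappa i}$, $i\le0$. The $Q_i$ converge as $i\to-\infty$ to some $Q$, and $|Q_i-Q|\le C2^{\kappa i}$. Then \eqref{eq:triangle} and \eqref{eq:scaling} give \eqref{eq:decay}.

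In the second case fix $\tau\ge1$ and take $m=\sup_{\rho>0}e(E,\rho)\min\{\rho,\tau\}^\kappa$. At a radius $\rho_*$ chosen as before,
\[
e(E,\rho\rho_*)\le2e(E,\rho_*)\max\{\rho^{-1},1\}^\kappa .
\]
Proposition~\ref{prop:key} forces $\rho_*<1$. Hence $e(E,\tau)\le2\tau^{-\kappa}$, and we conclude by letting $i\to+\infty$ in Lemma~\ref{lem:chain}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Set $\alpha=\kappa/(1+\beta)$.

\emph{Uniform decay at nearby points.} Let $E/R_j\to\bK$ with $R_j\to0$. Consider points $Z_j\in\partial E$ with $|Z_j|\le R_j/j$ and $\Theta_E(Z_j)\ge\Theta_{\bK}(0)$. The origin is such a point. The sets $E_j=(E-Z_j)/R_j$ converge to $\bK$. For $\rho_j\le1$ and fixed $R$, (P4) gives
\[
\Theta_{\bK}(0)\le\Theta_{E_j}(0,R\rho_j)\le\Theta_{E_j}(0,R)\longrightarrow\Theta_{\bK}(0).
\]
So every limit of $E_j/\rho_j$ is a cone, and Lemma~\ref{lem:persistence} applies with $\tau_j=0$.

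The points $Z_j$ were arbitrary. We may therefore fix a large $j$ such that, with $\delta=R_j/j$, Proposition~\ref{prop:decay} applies to $(E-Z)/R_j$ for every $Z\in S$. We obtain $Q_Z\in O(N)$ with
\begin{equation}\label{eq:uniform}
D\big(Q_Z(E-Z)/\rho\big)\le C\rho^\kappa\qquad(Z\in S,\ 0<\rho\le R_j).
\end{equation}
In particular, $Q_Z^{-1}\bK$ is the only tangent cone at $Z$.

\emph{Proof of (i).} At the origin this cone is $\bK$, so $Q_0\in\mathsf G$ and we may take $Q_0=I$. Since $d^{1+\beta}\le\omega$, estimate \eqref{eq:uniform} gives \eqref{eq:rate}.

Let $X\in\partial E$ be near $0$, with $r=|x|\ge\Lambda|X|^{1+\alpha}$. In $B_{cr}(X)$, estimate \eqref{eq:rate} traps $E$ between two parallel half-spaces at distance $C(c^2+\Lambda^{-1})r$. Choose $c$ small and then $\Lambda$ large. By (P3), $X$ is a regular point.

\emph{Proof of (ii).} Let $Z,Z'\in S$ be distinct, and put $\rho=|Z-Z'|$ and $L_Z=Q_Z^{-1}L$. The rigid motion
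\[
\mathsf TX=Q_{Z'}\Big(Q_Z^{-1}X+\frac{Z-Z'}\rho\Big)
\]
maps $Q_Z(E-Z)/\rho$ to $Q_{Z'}(E-Z')/\rho$, and $\mathsf TB_1\subset B_2$. By \eqref{eq:uniform} and Lemma~\ref{lem:motions}, $\mathsf T$ is within $C\rho^\kappa$ of a rigid motion which preserves $L$. Hence
\[
\dist(Z-Z',L_{Z'})\le C|Z-Z'|^{1+\kappa},\qquad
|\pi_Z-\pi_{Z'}|\le C|Z-Z'|^\kappa,
\]
where $\pi_Z$ is the orthogonal projection onto $L_Z$.

After decreasing $\delta$, each $L_Z$ is the graph over $L_0=L$ of a linear map $\Lambda_Z$ of norm at most $1/4$. For $Z=(x,y)$ and $Z'=(x',y')$ in $S$ we then have $|Z-Z'|\le2|y-y'|$, and
\[
|x-x'-\Lambda_{Z'}(y-y')|\le C|y-y'|^{1+\kappa},\qquad
|\Lambda_Z-\Lambda_{Z'}|\le C|y-y'|^\kappa .
\]
By Whitney's extension theorem, $S$ lies in the graph of a $C^{1,\kappa}$ map from $\R^k$ to $\R^n$.

\emph{Proof of (iii).} A translation changes neither the tangent cones at infinity nor the asserted estimate, so assume that $0\in\partial E$. Let $E/R_j\to\bK$ with $R_j\uparrow\infty$. All limits of $E/\rho$ as $\rho\to\infty$ are cones, by (P4). Lemma~\ref{lem:persistence}, with $E_j=E/R_j$ and $\tau_j=R_{j-1}/R_j$, shows that $e(E,\rho)\to0$ as $\rho\to\infty$.

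After a fixed dilation, the second part of Proposition~\ref{prop:decay} gives $D(QE/\rho)\le C\rho^{-\kappa}$. Thus the tangent cone at infinity is unique, and $Q\in\mathsf G$. The rate follows from $d^{1+\beta}\le\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:simons}, Theorem~\ref{thm:general} applies to $K_S$ for every $s\in(0,1)$.
\end{proof}

\end{document}
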